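# An unbounded attracting basin without curves to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an entire function with an invariant attracting basin that is unbounded but contains no curve tending to infinity. This answers in the negative the question, left open by work of Kisaka and of Baker and Domínguez in the 1990s, whether $\infty$ is accessible from every unbounded periodic Fatou component. The function has order two and three singular values, and can be chosen arbitrarily close to $2^{z^2}-1$.

## 1. Introduction

Let $f$ be a transcendental entire function and let $U$ be an unbounded invariant component of its Fatou set. The essential singularity then lies on the boundary of $U$, and this has strong consequences for the geometry of $U$. Devaney and Goldberg [DG] showed that, for the basin of an attracting fixed point of an exponential map, the Riemann map has radial limit $\infty$ on a dense subset of the circle. Baker and Weinreich [BW] proved in general that $\infty$ belongs to the impression of every prime end of $U$, unless $U$ is a Baker domain.

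Kisaka [K], and then Baker and Domínguez [BD], extended the theorem of Devaney and Goldberg. According to [BD], if $U$ is not a Baker domain, then the radial limit is $\infty$ on a dense set, *provided that* $\infty$ is accessible from $U$. This hypothesis means that some curve in $U$ tends to $\infty$. It also appears in later work on accesses to infinity [Ba, BFJK]. To our knowledge, it has remained open whether it is ever violated.

> *Is $\infty$ accessible from every unbounded periodic Fatou component of an entire function?*

We show that it is not, even for a function given by a simple formula.

**1.1. Theorem (Basins Without Curves to Infinity).** *There is a quadratic polynomial $P$ such that the function*
$$f(z)=\int_0^z t\,e^{P(t)}\,dt$$
*and the immediate basin $U$ of its superattracting fixed point $0$ have the following properties.*

*(a) $U$ is unbounded.*

*(b) No curve in $U$ tends to $\infty$.*

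*(c) $f$ has exactly two finite asymptotic values. Both lie on $\partial U$, and neither is accessible from $U$.*

*Such functions exist arbitrarily close to $2^{z^2}-1$, in the topology of locally uniform convergence.*

*Remark.* The Riemann map of $U$ therefore has no infinite radial limit, so the hypothesis in the theorem of Baker and Domínguez cannot be removed.

**1.2. Corollary (Arbitrary Multipliers).** *For every $\rho$ with $|\rho|<1$, there is an entire function of finite order, with three singular values, that has a fixed point of multiplier $\rho$ whose immediate basin is unbounded and contains no curve to $\infty$.*

We do not treat parabolic basins or Siegel disks.

Our starting point is an idea of Rottenfußer, Rückert, Rempe and Schleicher [RRRS, Section 6], who constructed a Julia set without curves to $\infty$. They gave a tract a sequence of *wiggles*, places where it runs far out and then turns back. The dynamics pulls these wiggles back, and any curve to $\infty$ would have to follow infinitely many of them.

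For functions of finite order, the tracts over $\infty$ cannot wiggle in this way [RRRS, Theorem 5.6]. We obtain wiggles from the finite asymptotic values instead. If an internal ray of $U$ lands at an asymptotic value, then one of its preimages tends to $\infty$. Nearby rays follow this preimage for a long way, and many of them then turn back. This creates a difficulty: the source of the wiggles is itself a curve to $\infty$.

We resolve it by letting two asymptotic values take turns. One is held at the end of a ray, and supplies wiggles. The other is moved slightly, to the end of a ray that has such a wiggle. Then the roles are exchanged. In the limit both accesses to $\infty$ are destroyed, and a pullback argument shows that there are no others.

### Previous results

Infinity is always accessible from a Baker domain. For hyperbolic entire functions, Bergweiler, Fagella and Rempe-Gillen [BFR] showed that every unbounded periodic Fatou component contains a curve to $\infty$. Theorem 1.1 shows that hyperbolicity cannot be replaced by finiteness of the order and of the singular set. This contrasts with the escaping set: by [RRRS, Theorem 1.2], every escaping point of our example can be joined to $\infty$ by a curve of escaping points.

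The folding of curves by an accessible asymptotic value is known from the construction of indecomposable continua and nonlanding rays for exponential maps [D, DJ, R1]. Successive perturbations were used by Sørensen [S] to obtain nonlanding rays for polynomials. Lemma 3.2 below is related to Rempe's argument in [R2], which confines an invariant set to finitely many fundamental domains.

### Structure of the article

Section 2 introduces a two-parameter family of entire functions. Section 3 gives a criterion for a basin in this family to contain no curve to $\infty$. In Section 4 we find parameters at which rays land at both asymptotic values, and in Section 5 we perturb them to create a wiggle. The proofs are completed in Section 6. An appendix collects some facts about conformal maps.

### Notation and basic definitions

We write $\mathbb H$ for the right half plane, $B_r=\{|z|<r\}$, $\mathbb D=B_1$ and $\mathbb T=\mathbb R/\mathbb Z$. The $n$-th iterate of $f$ is $f^n$. A curve *lands* at a point if it converges to that point.

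A *dyadic interval of generation $n\ge1$* is a component of $\mathbb T\setminus2^{-n}\mathbb Z$. We identify a non-dyadic angle $\alpha$ with its binary expansion, and write $\alpha|k$ for the word formed by its first $k$ digits. If $x$ is a finite word, then $x\alpha$ is the angle obtained by concatenation.

## 2. A Family with Two Asymptotic Values

Set $\kappa=\log2$ and $f_0(z)=e^{\kappa z^2}-1$. This function fixes $0$ and $1$, and $0$ is its only critical point. Its only finite asymptotic value is $-1$, and $f_0(-1)=1$. Let $Q=\{|w+1|<1/2\}$. Then
$$f_0^{-1}(Q)=\{\operatorname{Re}z^2<-1\}$$
has one component in the upper half plane and one in the lower. We move the asymptotic value independently in these two components, by a quasiconformal deformation as in [EL].

Fix a smooth function $\chi$ with compact support in $Q$ and $\chi(-1)=1$. Let $\Lambda\subset\mathbb C^2$ be a small ball around $\lambda_0=(-1,-1)$; we will shrink it finitely many times. For $\lambda=(a_+,a_-)\in\Lambda$, the maps
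$$\psi_\pm(w)=w+(a_\pm+1)\chi(w)$$
are diffeomorphisms of the plane. They are the identity outside $Q$ and send $-1$ to $a_\pm\in Q$. Define a quasiregular map by
$$F_\lambda=\psi_\pm\circ f_0\quad\text{on }\{\pm\operatorname{Im}z\ge0\}.$$
Let $\varphi_\lambda$ be the quasiconformal homeomorphism of $\mathbb C$ that fixes $0$ and $1$ and has the same Beltrami coefficient as $F_\lambda$. Then
$$f_\lambda=F_\lambda\circ\varphi_\lambda^{-1}$$
is entire and fixes $0$ and $1$. By the Ahlfors–Bers theorem, $\varphi_\lambda(z)$ is jointly continuous and is holomorphic in $\lambda$. Since $\varphi_{\lambda_0}$ is the identity, we may assume that
$$\varphi_\lambda(B_6)\subset B_9.\tag{2.1}$$

Using principal branches, put
$$g_0(w)=\sqrt{\log(1+w)/\kappa},\qquad g_\lambda=\varphi_\lambda\circ g_0\qquad(w\in\mathbb H).$$
Then $g_0(\mathbb H)\subset\{|\arg z|<\pi/4\}$, and $g_\lambda$ is an inverse branch of $f_\lambda$ that fixes $1$.

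**2.1. Lemma (Properties of the Family).**

*(a) $f_\lambda(z)$ is holomorphic in $(\lambda,z)$, and $f_\lambda'(z)=ze^{P_\lambda(z)}$ for a quadratic polynomial $P_\lambda$. The finite asymptotic values of $f_\lambda$ are $a_+$ and $a_-$.*

*(b) As $\lambda\to\lambda_0$, we have $g_\lambda/g_0\to1$ uniformly on $\mathbb H$.*

*(c) The map $\lambda\mapsto(a_+-\varphi_\lambda(-1),\,a_--\varphi_\lambda(-1))$ has a nondegenerate zero at $\lambda_0$.*

*Proof.* (a) The inverse branch $g_\lambda$ depends holomorphically on $\lambda$, so the Taylor coefficients of $f_\lambda$ at $1$ do too. Since $f_\lambda(z)$ is jointly continuous, it is jointly holomorphic.

If $\varphi_\lambda$ is $K$-quasiconformal, then $\varphi_\lambda^{-1}(z)=O(|z|^K)$ at $\infty$. Hence $f_\lambda$ has order at most $2K<3$. Its derivative has a simple zero at $0$ and no other zeros, so Hadamard's theorem gives the stated form with $\deg P_\lambda\le2$. The coefficient $\alpha(\lambda)$ of $z^2$ in $P_\lambda$ is close to $\kappa$, and hence nonzero.

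Suppose that $F_\lambda$ has a finite limit along a curve to $\infty$. If this limit were outside the support of $\chi$, it would be an asymptotic value of $f_0$, which is impossible. So the curve eventually stays in one component of $f_0^{-1}(Q)$, and the limit is $\psi_\pm(-1)=a_\pm$. Both values occur along the imaginary axis.

(b) We must show that $\varphi_\lambda(\zeta)/\zeta\to1$ uniformly for $\zeta\in g_0(\mathbb H)$. This holds on bounded sets, because $\varphi_\lambda$ is conformal on $\mathbb D$.

For large $z$ with $|\arg z|\le\pi/8$, integration by parts gives
$$\log(1+f_\lambda(z))=\alpha(\lambda)z^2+O(|z|),$$
uniformly in $\lambda$. Here we take the continuous branch that equals $\kappa z^2$ at $\lambda_0$. If $\zeta\in g_0(\mathbb H)$ is large, then $\arg\zeta$ is close to $0$, since $|\operatorname{Im}\kappa\zeta^2|<\pi/2$. Move the parameter from $\lambda_0$ along a segment. As long as $z=\varphi_\lambda(\zeta)$ stays in the region above, it satisfies $\alpha(\lambda)z^2+O(|z|)=\kappa\zeta^2$, and so
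$$\varphi_\lambda(\zeta)/\zeta=\sqrt{\kappa/\alpha(\lambda)}+O(1/|\zeta|).$$
This estimate prevents $z$ from leaving the region, and proves (b).

(c) Write $p(\lambda)=\varphi_\lambda(-1)$. If $a_+=a_-$, then $F_\lambda$ is even, so $\varphi_\lambda$ is odd and $p(\lambda)=-1$. Hence the Jacobian determinant at $\lambda_0$ is
$$1-\partial p/\partial a_+-\partial p/\partial a_-=1.\qquad\blacksquare$$

The positive real axis is invariant under $f_0$. It persists by a pullback argument of the kind used in [R3].

**2.2. Lemma (An Invariant Curve).** *There is an injective curve $c_\lambda:[0,\infty)\to\mathbb H\cup\{0\}$, depending holomorphically on $\lambda$, such that $c_\lambda(0)=0$, $c_\lambda(1)=1$,*
$$f_\lambda\circ c_\lambda=c_\lambda\circ f_0,\qquad\text{and}\qquad\operatorname{dist}_{\mathbb H}(c_\lambda(x),x)\le1\quad(x>0).$$

*Proof.* By Lemma 2.1(b), we may assume that $g_\lambda(\mathbb H)\subset\{|\arg z|<\pi/3\}$ and that $\operatorname{dist}_{\mathbb H}(g_\lambda,g_0)\le1/3$ everywhere. The first property implies that $g_\lambda$ contracts the hyperbolic metric of $\mathbb H$ by the factor $2/3$. Hence
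$$c_\lambda(x)=\lim_{n\to\infty}g_\lambda^n(f_0^n(x))$$
converges uniformly in this metric, and has all the stated properties except perhaps injectivity.

If $c_\lambda(x)=c_\lambda(y)$, then $f_0^n(y)/f_0^n(x)$ is bounded. For $y>x>0$ this is impossible, because $f_0(y)/f_0(x)\ge(y/x)^2$. $\blacksquare$

We denote the image of $c_\lambda$ by $C_0$. The parameter will often be omitted from the notation.

**2.3. Lemma (Lifts of Curves).** *Let $\gamma$ be a curve that starts at $0$ and afterwards avoids $C_0\cup\{a_+,a_-\}$. Let $\ell_\pm$ be the continuous logarithm of $1+\psi_\pm^{-1}\circ\gamma$ with initial value $0$. Then the two lifts of $\gamma$ under $f_\lambda$ that start at $0$ can be labeled $\gamma_+$ and $\gamma_-$ so that*
$$\kappa\,|\varphi_\lambda^{-1}\circ\gamma_\pm|^2=|\ell_\pm|.\tag{2.2}$$
*In particular, if $\gamma$ lands at $a_\pm$, then $\gamma_\pm$ tends to $\infty$.*

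*Proof.* The curve $g_0(C_0)\cup(-g_0(C_0))$, where $g_0(0)=0$, divides the plane into two domains $\Omega_\pm$, which are exchanged by $z\mapsto-z$. Each contains one component of $f_0^{-1}(Q)$, so we can label them such that $F_\lambda=\psi_\pm\circ f_0$ on $\Omega_\pm$.

A continuous square root $\sigma_\pm$ of $\ell_\pm/\kappa$ satisfies $f_0\circ\sigma_\pm=\psi_\pm^{-1}\circ\gamma$. It therefore avoids the dividing curve after its initial point. Choose its sign so that it lies in $\Omega_\pm$. Then $\gamma_\pm=\varphi_\lambda\circ\sigma_\pm$ are the two lifts. $\blacksquare$

## 3. Rays, Wedges and Wiggles

### Internal rays

Let $U=U_\lambda$ be the immediate basin of $0$. Let $\Phi=\Phi_\lambda$ be the unique conformal germ at $0$ with $\Phi(0)=0$ and $f(\Phi(\zeta))=\Phi(\zeta^2)$. For $\theta\in\mathbb T$ and $s$ near $-\infty$, put
$$R_\theta(s)=R_\theta^\lambda(s)=\Phi\bigl(\exp(-2^{-s}+2\pi i\theta)\bigr).\tag{3.1}$$
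We call $s$ the *depth*. The *ray* $R_\theta$ is continued by lifting, using
$$f(R_\theta(s))=R_{2\theta}(s-1).$$
If $R_{2\theta}$ is defined up to depth $s-1$ and avoids $a_\pm$ there, then $R_\theta$ is defined up to depth $s$. A ray is *complete* if it is defined for all real $s$.

Rays are injective and pairwise disjoint. Indeed, suppose that $R_\theta(s)=R_{\theta'}(s')$. Applying a high iterate gives $s=s'$ and $2^n\theta=2^n\theta'$. Since $f^n$ is locally injective along rays, the two rays agree at all smaller depths, so $\theta=\theta'$.

The ray $R_0$ is $c_\lambda((0,1))$. To see this, note that $\Phi'(0)$ is close to $1/\kappa$. So for small $x$, the point $\Phi^{-1}(c_\lambda(x))$ and all its iterated squares lie in $\{|\arg\zeta|<2\pi/3\}$, which forces this point to be positive. Thus $R_0$ lands at $1$, and $R_{1/2}$ lands at $\varphi_\lambda(-1)$.

We call $\lambda$ *unobstructed* if $a_+,a_-\notin U$. In this case $\Phi$ extends to a conformal isomorphism $\mathbb D\to U$, and (3.1) holds for all $s$. A compact subset of $U_\lambda$ lies in $U_\mu$ for all $\mu$ near $\lambda$. Hence the unobstructed parameters form a closed subset of $\Lambda$. On this set, $R^\lambda_\theta(s)$ is continuous in $(\lambda,\theta,s)$.

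### Wedges

Let $d\in2^{-n}\mathbb Z/\mathbb Z$. We write $C_d$ for the lift of $C_0$ under $f^n$ that begins along $R_d$, if this lift exists. It does exist when $C_{2d}$ exists and avoids $a_\pm$. Each $C_d$ is an arc from $0$ to $\infty$. As for rays, different arcs $C_d$ meet only at $0$. Also, $C_d$ meets no ray other than $R_d$, because its points beyond $R_d$ are not attracted to $0$.

If all the $C_d$ with $d\in2^{-n}\mathbb Z/\mathbb Z$ exist, they cut the plane into $2^n$ open *wedges* $W(I)$, one for each dyadic interval $I$ of generation $n$. The wedge $W(I)$ contains the rays with angles in $I$, and its closure is homeomorphic to a closed half plane.

We say that a triple $(\lambda,\theta_+,\theta_-)\in\Lambda\times\mathbb T^2$ is *aligned in generation $n$* if these wedges exist and there are dyadic intervals $I_\pm$ of generation $n$ with
$$\theta_\pm\in I_\pm\qquad\text{and}\qquad a_\pm\in W(I_\pm).$$
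We call $\lambda$ *regular* if it is unobstructed and the orbits of $a_\pm$ avoid $C_0$.

**3.1. Lemma (Properties of Wedges).**

*(a) Alignment in generation $n$ is an open condition.*

*(b) If $\lambda$ is regular, then all wedges exist. If, in addition, $\theta$ is not dyadic and $R_\theta$ lands at $x\in\mathbb C$, then the orbit of $x$ avoids $C_0$, and $x\in W(I)$ for every dyadic interval $I\ni\theta$.*

*Proof.* (a) At an aligned triple, the points $a_\pm$ lie on none of the finitely many arcs $C_d$ involved. By Lemma 2.2, the curve $C_0$ depends continuously on the parameter, uniformly in the spherical metric. If this is true of $C_{2d}$, then $C_d$ exists for nearby parameters, and its compact pieces vary continuously. Its tails are uniformly close to $\infty$, because their images are. By induction, all the arcs vary continuously in the same sense, and so $a_\pm$ remain in their wedges.

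(b) The points $a_\pm$ avoid all iterated preimages of $C_0$, so every $C_d$ exists. The point $f^j(x)\in\partial U$ is the landing point of $R_{2^j\theta}$. It therefore lies in the closure of a wedge $W(J)$ with $0\notin\overline J$, and this closure meets $C_0$ only at $0$. Hence $f^j(x)\notin C_0$ for all $j$. In particular, $x$ lies on no $C_d$, which gives the last claim. $\blacksquare$

### Rays that tend to infinity

Suppose that $\lambda$ is unobstructed and that $R_\xi$ tends to $\infty$. We define its *exit depth* by
$$\tau(\xi)=\tau_\lambda(\xi)=\max\{s:|R_\xi(s)|\le10\}.$$
Since $1\notin U$, Koebe's theorems give $|\Phi(\zeta)|\le4|\zeta|/(1-|\zeta|)^2<4$ for $|\zeta|\le1/e$. Hence $\tau(\xi)>0$.

The next lemma is the source of all our wiggles. However far a preimage of $R_\xi$ has gone out before, it is back in $B_9$ at the moment when $R_\xi$ leaves $\overline{B_{10}}$ for good.

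**3.2. Lemma (Preimages Turn Back).** *Let $\lambda$ be unobstructed, let $R_\xi$ tend to $\infty$, and let $2\eta=\xi$. Then $R_\eta$ tends to $\infty$, and*
$$|R_\eta(\tau(\xi)+1)|<9.$$
*In particular, $\tau(\eta)>\tau(\xi)+1$.*

*Proof.* The first claim is clear. Since $\xi\ne0$, Lemma 2.3 applies to $\gamma=R_\xi$, and $R_\eta=\gamma_\pm$ for one choice of sign. The curve $\tilde\gamma=\psi_\pm^{-1}\circ\gamma$ is an arc from $0$ to $\infty$ that meets $C_0$ only at $0$ and avoids $-1$. It contains the tail $T=R_\xi([\tau(\xi),\infty))$, on which $|w|\ge10$.

Let $D$ be the component of $\mathbb C\setminus(C_0\cup\tilde\gamma)$ that does not contain $-1$. On $\overline D$ there is a continuous branch $\ell$ of $\log(1+w)$ with $\ell(0)=0$. Along $\tilde\gamma$ it agrees with $\ell_\pm$. We estimate $\operatorname{Im}\ell$ in three steps.

* On $C_0\subset\mathbb H\cup\{0\}$, we have $|\operatorname{Im}\ell|<\pi/2$.
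* A large circle around $-1$ contains a crosscut of $D$ that joins $C_0$ to $T$. Along it, $\operatorname{Im}\ell$ changes by at most $2\pi$.
* Since $C_0\subset\mathbb H\cup\{0\}$, there is a branch of $\arg w$ on $\mathbb C\setminus C_0$ with values in $(-\pi/2,5\pi/2)$. On $T$ we also have $|\arg(1+1/w)|<1/2$. So $\operatorname{Im}\ell$ varies by at most $3\pi+1$ on $T$.

Hence $|\operatorname{Im}\ell|<19$ on $T$. At the first point of $T$, it follows that $|\ell|<\log11+19<36\kappa$. The estimate now follows from (2.2) and (2.1). $\blacksquare$

This reduces the question of accessibility to the behavior of four rays.

**3.3. Theorem (Criterion for Inaccessibility).** *Suppose that $\lambda$ is unobstructed and that $(\lambda,\theta_+,\theta_-)$ is aligned in every generation. Suppose also that no ray $R_\eta$ with $2\eta\in\{\theta_+,\theta_-\}$ tends to $\infty$. Then no curve in $U$ tends to $\infty$.*

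*Proof.* We first show that if $R_t$ tends to $\infty$, then so does $R_{2t}$.

By hypothesis $2t\ne\theta_\pm$, and $2t\ne0$ because $R_0$ and $R_{1/2}$ are bounded. Choose a dyadic interval $J$ whose closure contains $2t$ but neither of $\theta_\pm$. By alignment, the closed wedge $\overline{W(J)}$ contains neither of $a_\pm$. So each function $\log(1+\psi_\pm^{-1}(w))$ has a continuous branch on $\overline{W(J)}$ that vanishes at $0$, and this branch is bounded on bounded subsets. By (2.2), one of these two branches tends to $\infty$ along $R_{2t}\subset\overline{W(J)}$. Hence $R_{2t}$ tends to $\infty$.

Now suppose that $U$ contains a curve to $\infty$. By Lindelöf's theorem (Theorem A.2), some ray $R_t$ tends to $\infty$. Then so do all the rays $R_{2^nt}$. Lemma 3.2 gives
$$\tau(t)>\tau(2^nt)+n>n$$
for all $n\ge1$, a contradiction. $\blacksquare$

## 4. Admissible Parameters

We write $a_\pm(\mu)$ for the coordinates of $\mu\in\Lambda$. Wedges keep rays away from these two points, and so allow us to follow many rays at once as the parameter changes.

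**4.1. Lemma (Motion of Rays).** *Let $\lambda$ be regular, and let $N\subset\Lambda$ be a ball or an embedded holomorphic disk containing $\lambda$. Let $I_\pm$ be dyadic intervals of generation $n$. Suppose that, for all $\mu\in N$, the wedges of generation $n$ exist and $a_\pm(\mu)\in W(I_\pm)$.*

*Put $I=I_+\cup I_-$. If $a_-(\mu)$ is not attracted to $0$ for any $\mu\in N$, we may instead put $I=I_+$. Define*
$$E=\{\theta:2^j\theta\notin I\text{ for all }j\ge1\}.$$

*(a) The rays $R_\theta^\mu$ with $\theta\in E$ and $\mu\in N$ are complete. The assignments*
$$R_\theta^\lambda(s)\mapsto R_\theta^\mu(s)\quad(\theta\in E),\qquad c_\lambda(x)\mapsto c_\mu(x)\quad(x\ge1)$$
*extend to a holomorphic motion $h_\mu$ of a compact subset of the sphere, fixing $0$ and $\infty$.*

*(b) Suppose that $\theta\in E$ is not dyadic and that $R_\theta^\lambda$ lands at $x\in\mathbb C$. Then $R_\theta^\mu$ lands at $h_\mu(x)\in\mathbb C$. The $f_\mu$-orbit of this point avoids $C_0$ and does not tend to $0$.*

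*Proof.* The set $E$ is invariant under doubling and contains $0$. Let $\theta\in E$. As far as it is defined, $R_{2\theta}^\mu$ stays outside the wedges over $I$, and it consists of points attracted to $0$. So it avoids both $a_\pm(\mu)$. By induction on the depth, all rays with angles in $E$ are complete. They depend holomorphically on $\mu$ by the implicit function theorem.

The assignments in (a) are injective, so they extend to the closure by the $\lambda$-lemma (Theorem A.3). The two ends of $C_0$ show that $0$ and $\infty$ are fixed.

By continuity, $h_\mu\circ f_\lambda=f_\mu\circ h_\mu$ at all finite points. In (b), the orbit of $x$ lies in $\partial U_\lambda$, and it avoids $C_0$ by Lemma 3.1(b). The conclusions follow because $h_\mu$ is a homeomorphism onto its image that carries $C_0$ to $C_0$. $\blacksquare$

Given two angles $\theta_\pm$, write $O$ for the closure of $\{2^j\theta_+,\,2^j\theta_-:j\ge1\}$.

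**4.2. Definition (Admissible Triples).** *A triple $(\lambda,\theta_+,\theta_-)$ is admissible if the following hold.*

*(A1) $\lambda$ is regular, and $R_{\theta_\pm}$ lands at $a_\pm$.*

*(A2) $\theta_+\ne\theta_-$, and $O$ contains none of $0$, $\theta_+$, $\theta_-$.*

*(A3) If $p_\pm(\mu)$ denotes the landing point of $R^\mu_{\theta_\pm}$, then $(a_+-p_+,\,a_--p_-)$ has a nondegenerate zero at $\lambda$.*

*Remark.* Condition (A3) makes sense. By (A1), (A2) and Lemma 3.1(b), the triple is aligned in every generation. In a high generation, the intervals $I_\pm$ avoid $O$. Lemmas 3.1(a) and 4.1 then show that $p_\pm(\mu)$ is defined and holomorphic near $\lambda$, and is not attracted to $0$.

**4.3. Proposition (Existence of Admissible Triples).** *There are admissible triples with $\lambda$ arbitrarily close to $\lambda_0$.*

*Proof.* We begin with $f_0$, which is unobstructed. By symmetry, its rays with angles in $(0,1/2)$ lie in the upper half plane $H$. The formula for $g_0$ defines a map from $H$ into the open first quadrant, which takes $R_\theta$ to $R_{\theta/2}$. Hence the map
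$$A(w)=-\overline{g_0(w)}$$
sends $H$ to itself and satisfies $A(R_{1/3}(s))=R_{1/3}(s+1)$. Its second iterate $A^2$ is a holomorphic inverse branch of $f_0^2$, and is not an automorphism of $H$.

The map $A$ extends continuously to the closure of $H$ in the sphere. It sends the positive real axis to the negative one, and the negative one into $H\cup\{\infty\}$. So the only boundary fixed points of $A^2$ are $0$ and $\infty$. No orbit in $H$ converges to either, since $|A(w)|>|w|$ near $0$ and $|A(w)|<|w|$ near $\infty$. By the Denjoy–Wolff theorem, the iterates of $A^2$ converge to an attracting fixed point in $H$. Thus $R_{1/3}$ and $R_{2/3}$ land at a non-real repelling cycle of period two.

These two rays and their landing points avoid $-1$. For $\lambda$ in a small ball $N$ around $\lambda_0$, the rays therefore remain complete, vary continuously, and land at the continuation of the cycle. Indeed, long initial pieces vary continuously, and the remaining parts are obtained by iterating the contracting inverse branches near the cycle.

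For $f_0$, the preimage $R_{1/6}$ leaves $0$ in the direction $\pi/3$, and lies in the open first quadrant together with its landing point. After shrinking $N$, this ray and its landing point $x_1(\lambda)$ lie in $\mathbb H$ for all $\lambda\in N$.

Put $\eta_k=2^{-k}/3$. Then $R_{\eta_k}=g_\lambda^{k-1}(R_{1/6})$ lands at $x_k(\lambda)=g_\lambda^{k-1}(x_1(\lambda))$, and $x_k\to1$ locally uniformly on $N$. The preimage $R_{1/2+\eta_{k+1}}$ of $R_{\eta_k}$ lands at
$$y_k(\lambda)=\varphi_\lambda\bigl(-g_0(x_k(\lambda))\bigr).$$
This is a holomorphic function of $\lambda$, and it converges to $\varphi_\lambda(-1)$ as $k\to\infty$. By Lemma 2.1(c), for large $k$ the map $(a_+-y_k,\,a_--y_{k+1})$ has a nondegenerate zero $\lambda_k$, and $\lambda_k\to\lambda_0$.

Take $\theta_+=1/2+\eta_{k+1}$ and $\theta_-=1/2+\eta_{k+2}$. At $\lambda_k$, both asymptotic values eventually map to the cycle of period two. This cycle meets neither $U$ nor $C_0$, so (A1) holds. Since $O=\{2/3,\eta_0,\dots,\eta_{k+1}\}$, we have (A2). Condition (A3) holds by construction. $\blacksquare$

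## 5. Creating a Wiggle

At an admissible triple, some preimage of $R_{\theta_+}$ tends to $\infty$. We now perturb the triple so that the corresponding ray returns to $B_{10}$ at a large depth.

**5.1. Proposition (Inserting a Wiggle).** *Let $(\lambda,\theta_+,\theta_-)$ be admissible. Then there are admissible triples $(\lambda_k,\theta_k,\theta_-)$ converging to it, and depths $s_k\to\infty$, such that*
$$|R_\eta^{\lambda_k}(s_k)|<10\qquad\text{whenever }2\eta=\theta_k.$$
*The same holds with the roles of $+$ and $-$ exchanged.*

*Proof.* The two signs play symmetric roles, so we prove only the first statement. We first work at the parameter $\lambda$.

By Lemma 2.3, there is an angle $\omega$ with $2\omega=\theta_-$ whose ray tends to $\infty$. Since $\theta_-\notin O$, we have
$$\omega\notin O\cup\{\theta_+,\theta_-\}.\tag{5.1}$$
For $k,m\ge1$, set
$$\xi_k=(\theta_+|k)\,\omega,\qquad\omega_m=(\omega|m)\,\omega.$$
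By Lemma 3.2, the rays at these angles tend to $\infty$, and $\tau(\omega_m)>m$. Define
$$T_k=\max\{s:|R_{\xi_k}(s)|\le11\},\qquad m_k=\lceil T_k\rceil+k.$$

Since $0\notin O$, there is a number $q$ such that neither $\theta_+$ nor $\theta_-$ has $q$ consecutive zeros in its expansion. Let $Y$ be the set of infinite concatenations of the two words $0^q01$ and $0^q11$. Let $\widehat Y$ be the union of $Y$ and its forward images. This set is compact, and contains no point of the orbits of $0$, $\theta_+$ or $\theta_-$.

We look for a ray that follows $R_{\xi_k}$ for a long way, and then comes back to land near $a_+$.

*Claim 1. There are integers $m_k'\ge0$ and angles $y_k\in Y$ such that the ray at the angle*
$$\theta_k=(\theta_+|k)(\omega|m_k)(\omega|m_k')\,y_k$$
*lands at a point $x_k$, with $x_k\to a_+$.*

*Proof.* By (5.1), there is a dyadic interval $J\ni\omega$ that avoids $O\cup\{\theta_+,\theta_-\}$. The simply connected domain $V=W(J)$ then contains no point of the orbit of any singular value. Hence there are inverse branches $G_k$ of $f^k$ on $V$ with
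$$G_k(R_\eta(s))=R_{(\theta_+|k)\eta}(s+k)\qquad(\eta\in J).$$
They omit $0$ and $1$, so they form a normal family.

For fixed $\eta$ and $s$, the point on the right has bounded hyperbolic distance in $U$ from $R_{\theta_+}(k)$. The latter tends to $a_+\in\partial U$, and hence so does the former. By Vitali's theorem, $G_k\to a_+$ locally uniformly on $V$.

Choose a dyadic interval $J'\ni\omega$ with $\overline{J'}\subset J$. For large $m$, the point $z_m=R_{\omega_m}(\tau(\omega_m))$ lies in
$$\overline{W(J')}\cap\partial B_{10},$$
which is a compact subset of $V$. Therefore $G_k(z_{m_k})\to a_+$.

The point $G_k(z_{m_k})$ lies on the ray of angle $(\theta_+|k)(\omega|m_k)\omega$, at depth $k+\tau(\omega_{m_k})$. Round this depth up to an integer $n_k$; then $n_k\ge k+m_k$. Let $\theta_k$ consist of the first $n_k$ digits of this angle, followed by an angle $y_k\in Y$. This has the required form.

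By Lemma A.1, we can choose $y_k$ so that the spherical length of $R_{\theta_k}([n_k,\infty))$ tends to zero. The point $R_{\theta_k}(n_k)$ has bounded hyperbolic distance in $U$ from $G_k(z_{m_k})$, and so tends to $a_+$. The claim follows. $\triangle$

*Claim 2. Some neighborhood of $\theta_+$ contains none of the angles $2^j\theta_k$ and $2^j\xi_k$ with $j,k\ge1$.*

*Proof.* The set $O'=O\cup\{\theta_-,\omega\}$ is compact, is invariant under doubling, and omits $\theta_+$. Each of the angles in question has the form
$$(\alpha|i)(\omega|m)(\omega|m')\,y,\qquad\alpha\in O',\quad i,m,m'\ge0,\quad y\in\widehat Y\cup\{\omega\}.$$
Consider a convergent sequence of such angles. After passing to a subsequence, each of $i$, $m$, $m'$ is constant or tends to infinity. If $i\to\infty$, then the limit belongs to $O'$. Otherwise, the orbit of the limit meets $\widehat Y\cup\{\omega\}$. By (5.1) and the choice of $Y$, the limit is not $\theta_+$ in either case. $\triangle$

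We now move $a_+$ to the end of the new ray, while holding $a_-$ at the end of $R_{\theta_-}$.

Choose dyadic intervals $I_\pm\ni\theta_\pm$ of the same generation, such that $I_+$ avoids $O'$ and all the angles in Claim 2. By (A3), the equation $a_-=p_-$ defines a smooth complex curve near $\lambda$. Let $\Sigma$ be a small disk around $\lambda$ in this curve. On $\Sigma$, the point $a_-(\mu)=p_-(\mu)$ is not attracted to $0$. So Lemma 4.1 applies on $\Sigma$ with $I=I_+$.

The resulting set $E$ contains $\theta_\pm$, $\omega$, and all $\theta_k$ and $\xi_k$. We thus have a single holomorphic motion $h_\mu$, independent of $k$, that carries all the corresponding rays.

By Claim 1, the functions $a_+(\mu)-h_\mu(x_k)$ converge locally uniformly on $\Sigma$ to $a_+(\mu)-p_+(\mu)$. By (A3), the limit has a simple zero at $\lambda$. By Hurwitz's theorem, for large $k$ these functions have simple zeros $\lambda_k\in\Sigma$, with $\lambda_k\to\lambda$. Clearly also $\theta_k\to\theta_+$.

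*Claim 3. For large $k$, the triple $(\lambda_k,\theta_k,\theta_-)$ is admissible.*

*Proof.* Condition (A1) follows from Lemma 4.1(b).

The angle $\theta_k$ lies in $I_+$. This open interval contains neither $\theta_-$ nor any of the angles $2^j\theta_k$, $2^j\theta_-$ with $j\ge1$. Moreover, every point in the closure of the orbit of $\theta_k$ eventually maps into $\widehat Y$, and so differs from $0$ and $\theta_-$. Together with (A2) for the original triple, this gives (A2).

Finally, $a_--p_-$ has nonzero differential at $\lambda_k$, whose kernel is the tangent line of $\Sigma$. The restriction to $\Sigma$ of the other function in (A3) is $a_+(\mu)-h_\mu(x_k)$, which has a simple zero at $\lambda_k$. This proves (A3). $\triangle$

It remains to find the wiggle. As $k\to\infty$, the maps $h_{\lambda_k}$ tend to the identity uniformly in the spherical metric. For large $k$, they therefore send points of modulus greater than $11$ to points of modulus greater than $10$. The rays $R_\omega^{\lambda_k}$ and $R_{\xi_k}^{\lambda_k}$ tend to $\infty$. By Lemma 3.2 and the definition of $T_k$,
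$$k<\tau_{\lambda_k}(\xi_k)\le T_k.$$
Put $s_k=\tau_{\lambda_k}(\xi_k)+1$.

Let $2\eta=\theta_k$. Since $\theta_k$ and $\xi_k$ share their first $m_k$ digits, there is an angle $\eta'$ with $2\eta'=\xi_k$ and
$$|\eta-\eta'|\le2^{-m_k}\le2^{1-k}\,2^{-s_k}.$$
By Lemma 3.2, $|R^{\lambda_k}_{\eta'}(s_k)|<9$. By (3.1), the hyperbolic distance in $U_{\lambda_k}$ from this point to $R^{\lambda_k}_\eta(s_k)$ is $O(2^{-k})$. The domain $U_{\lambda_k}$ is simply connected and omits $1$, so its hyperbolic density is at least $1/22$ at points of $B_{10}$. Hence $|R^{\lambda_k}_\eta(s_k)|<10$ for large $k$. $\blacksquare$

## 6. The Counterexample

*Proof of Theorem 1.1.* Let $X$ be the closure in $\Lambda\times\mathbb T^2$ of the set of admissible triples. This space is locally compact, and all parameters occurring in it are unobstructed. By Proposition 4.3, it contains triples with $\lambda$ arbitrarily close to $\lambda_0$.

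For $n\ge1$, let $X_n\subset X$ consist of the triples that are aligned in generation $n$ and satisfy
$$U\not\subset\overline{B_n},\qquad\operatorname{dist}(a_\pm,U)<1/n,\qquad a_+\ne a_-.$$
This set is open, by Lemma 3.1(a) and the persistence of compact subsets of $U$. It contains every admissible triple: there, $U$ is unbounded by Lemma 2.3, and $a_+$ and $a_-$ are boundary points of $U$ that lie in different wedges. So $X_n$ is dense in $X$.

Let $X_n^\pm\subset X$ consist of the triples for which there is $s>n$ such that
$$|R_\eta(s)|<10\quad\text{for both angles }\eta\text{ with }2\eta=\theta_\pm.$$
These sets are open by the continuity of rays, and dense by Proposition 5.1.

By Baire's theorem, the intersection of all the sets $X_n$, $X_n^+$ and $X_n^-$ is dense in $X$. Choose a triple in this intersection, with $\lambda$ as close to $\lambda_0$ as desired, and let $f=f_\lambda$. By Lemma 2.1(a), $f$ has the stated form.

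The basin $U$ is unbounded, and the hypotheses of Theorem 3.3 hold. This proves (a) and (b). The asymptotic values $a_\pm$ are distinct and lie on $\partial U$. If one of them were accessible, then by Theorem A.2 it would be the landing point of a ray, necessarily different from $R_0$. By Lemma 2.3, a preimage of this ray would tend to $\infty$, contradicting (b). This proves (c). $\blacksquare$

*Proof of Corollary 1.2.* We apply the standard surgery for changing a multiplier (compare [BF]) to the function $f$ just constructed.

Let $\beta(z)=z(z+\rho)/(1+\bar\rho z)$. Choose $r<1$ so that $B_r$ contains the critical value of $\beta:\mathbb D\to\mathbb D$. Then $\beta^{-1}(B_r)$ is a smooth Jordan domain containing $\overline{B_r}$. Choose an orientation-preserving diffeomorphism
$$\Theta:\overline{B_{1/2}}\to\beta^{-1}(\overline{B_r})\qquad\text{with}\qquad\Theta(\zeta^2)=\beta(\Theta(\zeta))\quad(|\zeta|=1/2).$$
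On $D=\Phi(B_{1/2})$, replace $f$ by $\Phi\circ\Theta^{-1}\circ\beta\circ\Theta\circ\Phi^{-1}$. This gives a quasiregular map that sends $D$ into itself and preserves the complex structure induced on $D$ by $\Theta\circ\Phi^{-1}$. Pull this structure back to all points whose orbits enter $D$, and use the standard structure elsewhere. The dilatation is bounded, because the map is holomorphic outside $\overline D$.

By the measurable Riemann mapping theorem, a quasiconformal homeomorphism $h$ of $\mathbb C$ conjugates the modified map to an entire function. This function has three singular values, and it has finite order by the Hölder continuity of $h^{\pm1}$ at $\infty$. It has a fixed point of multiplier $\rho$ that attracts $h(D)$. The modification does not change the set of points whose orbits enter $D$, so the immediate basin is $h(U)$. This domain is unbounded and contains no curve to $\infty$. $\blacksquare$

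## Appendix A. Some Facts about Conformal Maps

The first result is a form of Beurling's length–area argument for radial limits; compare [P, Chapter 9].

**A.1. Lemma (Rays with Short Tails).** *Let $\Phi:\mathbb D\to\mathbb C\setminus\{1\}$ be univalent, and define rays by (3.1). Let $Y$ be the set of infinite concatenations of two distinct binary words of the same length $b$. Then there is a sequence $\varepsilon_n\to0$ with the following property. For every word $x$ of length $n\ge1$, there is $y\in Y$ such that $R_{xy}([n,\infty))$ has spherical length at most $\varepsilon_n$.*

*Proof.* For a word $w$ of length $j$, let $A_w$ be the spherical area of
$$\{R_\eta(s):\eta\text{ begins with }w,\ j\le s\le j+b\}.$$
The corresponding subset of $\mathbb D$ has bounded hyperbolic diameter, and its sides have length comparable to $2^{-j}$. By Koebe's theorems, each of $|\Phi'|$ and $|\Phi-1|$ varies by a bounded factor on this set, and hence so does the spherical derivative. So if $\eta$ begins with $w$, then $R_\eta([j,j+b])$ has spherical length at most $C\sqrt{A_w}$, where $C$ depends only on $b$.

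Let $\mathcal W_i$ consist of the $2^i$ words formed by $x$ followed by $i$ of the given blocks. The sets associated with the words in $\bigcup_i\mathcal W_i$ have disjoint interiors. Their total area is at most the spherical area $\delta_n$ of the set of points of depth at least $n$, and $\delta_n\to0$.

Choose the blocks of $y$ independently and with equal probabilities. By the Cauchy–Schwarz inequality, the expected length of $R_{xy}([n,\infty))$ is at most
$$C\sum_{i\ge0}\sum_{w\in\mathcal W_i}2^{-i}\sqrt{A_w}\le C\Bigl(\sum_{i\ge0}2^{-i}\Bigr)^{1/2}\sqrt{\delta_n}=C\sqrt{2\delta_n}.$$
Some $y$ therefore satisfies this bound. $\blacksquare$

We also used two classical theorems.

**A.2. Theorem (Lindelöf; see [P, Chapter 2]).** *Let $\Phi:\mathbb D\to U$ be a conformal isomorphism. If a curve in $U$ lands at a point $x$ of the boundary of $U$ in the sphere, then $x$ is a radial limit of $\Phi$.*

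**A.3. Theorem ($\lambda$-Lemma [MSS]).** *Let $N$ be a disk or ball with base point $\lambda$, and let $Z\subset\widehat{\mathbb C}$. Let $h_\mu:Z\to\widehat{\mathbb C}$, $\mu\in N$, be a holomorphic motion; that is, each $h_\mu$ is injective, $h_\lambda$ is the identity, and $h_\mu(z)$ is holomorphic in $\mu$. Then $h$ extends to a holomorphic motion of the closure of $Z$, which is jointly continuous in $(\mu,z)$.*
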